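\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\sc Proof}:}{\hfill$\Box$\medskip}

\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\Br}{{\rm Br}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\tG}{\tilde{\mathbf{G}}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

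\begin{center}{\bf Source algebras of blocks with extraspecial defect groups}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For $p\geq5$ we determine the source algebras of the blocks whose defect groups are extraspecial $p$-groups of any order and exponent, with the single exception of $p_-^{1+2}$. Puig's finiteness conjecture follows for these groups. We prove it more generally for every $p$-group of class at most $p-3$ in which no nontrivial cyclic normal subgroup has a complement. The main step is to show that the simple module of a block with one simple module is algebraic. This also gives Puig's conjecture for nilpotent blocks with arbitrary defect groups when $p\geq5$.
\end{abstract}

\section{Introduction and main results}

Fix a prime $p$ and a complete discrete valuation ring $\cO$ of characteristic zero whose residue field $k$ is algebraically closed of characteristic $p$. Donovan's conjecture says that the blocks with a given defect group $D$ fall into finitely many Morita equivalence classes. A proof, over $k$ and over $\cO$, has recently been announced in~\cite{oa}. Puig's finiteness conjecture~\cite[Conjecture 6.4.2]{li} makes the stronger prediction that these blocks have only finitely many source algebras. It holds when $D$ is cyclic~\cite{li96} or a Klein four group~\cite{cekl}. To our knowledge it has not been proved for any noncyclic group of odd order, even if only nilpotent blocks are considered.

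An and Eaton~\cite{ae} classified the blocks with defect group $p_+^{1+2}$, for $p\geq5$, up to basic Morita equivalence. This determines each source algebra only up to an unknown endopermutation module, for which there are infinitely many candidates. We find exactly which modules occur, and we extend the classification to extraspecial groups of every order.

Write $\cV(D)$ for the set of isomorphism classes of self-dual indecomposable endopermutation $\cO D$-lattices with vertex $D$. For odd $p$ it has $2^{c(D)}$ elements, where $c(H)$ denotes the number of conjugacy classes of nontrivial cyclic $p$-subgroups of a group $H$. If $D\leq H$, call $V\in\cV(D)$ \emph{$H$-stable} if its character has the same sign on $H$-conjugate elements of $D$. If $A$ is a source algebra with defect group $D$, put
\[
A^V=e\,(\End_\cO(V)\otimes_\cO A)\,e,
\]
where $e$ is a primitive idempotent of $(\End_\cO(V)\otimes_\cO A)^D$ with $\Br_D(e)\neq0$. Such an $e$ is unique up to conjugacy.

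\begin{theorem}\label{main}
Let $p\geq5$ and let $D$ be an extraspecial $p$-group not isomorphic to $p_-^{1+2}$. Up to isomorphism, the source algebras of the blocks with defect group $D$ are precisely the algebras $A^V$, where $A$ is a source algebra of a block of maximal defect of a group $H$ with Sylow $p$-subgroup $D$, the lattice $V\in\cV(D)$ is $H$-stable, and one of the following holds:
\begin{enumerate}[(a)]
\item $H=D\rtimes\hat E$, where $\hat E$ is a central $p'$-extension of a $p'$-subgroup of $\Aut(D)$;
\item $H=(C_p\times C_p)\rtimes X$, where $SL_2(p)\leq X\leq GL_2(p)$;
\item $Z(H)$ is a $p'$-subgroup of $H'$, and $H/Z(H)$ is almost simple with socle $PSL_3(p)$ or $PSU_3(p)$;
\item $Z(H)$ is a $p'$-subgroup of $H'$, and $H/Z(H)$ is almost simple with socle $HS$, $McL$, $Ru$, $Co_3$, $Co_2$ or $Th$ $(p=5)$; $He$, $O'N$ or $Fi_{24}'$ $(p=7)$; $J_4$ $(p=11)$; or $M$ $(p=13)$.
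\end{enumerate}
Cases (b)--(d) occur only for $D\cong p_+^{1+2}$. For each $H$ there are $2^{c(H)}$ choices of $V$.
\end{theorem}

We do not claim that different choices always give non-isomorphic algebras. For $D\cong p_+^{1+2}$ the groups $H$ are those found in~\cite{ae}.

\begin{corollary}\label{inertial}
Let $p\geq5$ and let $B$ be a block with an extraspecial defect group of order at least $p^5$. Then $B$ is basic Morita equivalent to its Brauer correspondent. In particular the two blocks have the same number of simple modules and the same number of irreducible characters of each height, so the Alperin--McKay conjecture holds for $B$.
\end{corollary}

The finiteness contained in Theorem~\ref{main} holds much more widely.

\begin{theorem}\label{puig}
Let $p\geq5$. Let $D$ be a $p$-group of nilpotency class at most $p-3$ in which no nontrivial cyclic normal subgroup has a complement. Then Puig's conjecture holds for $D$: the blocks with defect group $D$ have only finitely many source algebras, up to isomorphism of interior $D$-algebras.
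\end{theorem}

The hypothesis holds for every non-metacyclic group of class at most $p-3$ with cyclic centre. Examples are the groups $D$ of Theorem~\ref{main} and the Sylow $p$-subgroups of $SL_n(p)$ for $3\leq n\leq p-2$.

Both theorems depend on the next one, in which the defect groups are arbitrary. A module is \emph{algebraic} if its tensor powers have only finitely many indecomposable summands up to isomorphism.

\begin{theorem}\label{nilp}
Let $p\geq5$. If a block of a finite group has only one simple module, then that module is algebraic. The source algebras of the nilpotent blocks with defect group $D$ are precisely the $2^{c(D)}$ algebras $\End_\cO(V)\otimes_\cO\cO D$ with $V\in\cV(D)$.
\end{theorem}

Puig~\cite{pu88} showed that a nilpotent block has a source algebra of this shape for some endopermutation lattice $V$. The problem was to show that $V$ has finite order in the Dade group. Salminen~\cite{sa} did this for $p\geq5$ when the block arises from a $p$-group acting on a block of defect zero, and Mazza~\cite{ma} constructed the examples. Blocks with one simple module, and blocks whose simple modules are conjugate under automorphisms, are studied in~\cite{mns} and~\cite{jzz}. Zhang and Zhou~\cite{zz} show that a block with one simple module is Morita equivalent to a block of a solvable group. What Theorem~\ref{nilp} adds is control of the source.

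The geometric part of the proof shows that the tensor square of the Bonnaf\'e--Rouquier bimodule is a $p$-permutation module, also in the presence of field automorphisms. It combines the local results of~\cite{bdr}, restriction of scalars as used by Ruhstorfer~\cite{ru}, and the link between representation spheres and the Dade group found in~\cite{by}. We then follow the reduction of~\cite{ae}, replacing the case analysis of groups of Lie type by a uniform argument. We use the classification of finite simple groups, but not~\cite{oa}.

Two gaps remain. We do not treat $p=2$ or $p=3$. For $D\cong p_-^{1+2}$ we obtain only a reduction, Proposition~\ref{class}, which leaves infinitely many groups of Lie type extended by a field automorphism.

Section~\ref{back} contains background and Section~\ref{lie} fixes notation for groups of Lie type. Theorem~\ref{nilp} is proved in Section~\ref{one}, apart from the existence of the blocks. Section~\ref{small} concerns quasisimple groups acted on by a defect group of small class. The reductions and the proofs of Theorem~\ref{puig} and Corollary~\ref{inertial} are in Section~\ref{red}. In Section~\ref{real} we construct the required blocks and finish the proofs of Theorems~\ref{main} and~\ref{nilp}.

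\section{Notation and background results}\label{back}

From now on $p\geq5$. For block theory we refer to~\cite{li}, and for endopermutation modules to~\cite{th}.

Let $P$ be a $p$-group. An endopermutation lattice having a summand with vertex $P$ has only one such indecomposable summand up to isomorphism, called its \emph{cap}. The set $\cV(P)$ is a group, the product being the cap of the tensor product. The torsion subgroup of the Dade group of $P$ over $k$ is elementary abelian of order $2^{c(P)}$, and is detected by restriction to cyclic subgroups (\cite{bt},~\cite[Section 13]{ct}). Each of its elements has a unique indecomposable endopermutation lift of determinant one, which is therefore self-dual. This identifies the torsion subgroup with $\cV(P)$.

\begin{lemma}\label{sign}
If $V\in\cV(P)$ and $x\in P$, then the character value $\chi_V(x)$ is a nonzero integer. Its sign $\epsilon_V(x)$ depends only on $\langle x\rangle$, and $V\mapsto\epsilon_V$ is an injective homomorphism.
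\end{lemma}

\begin{proof}
If $W$ is an endopermutation lattice with cap $W_0$, then $W\otimes W_0^*$ is a permutation lattice with a trivial summand. Hence
\begin{equation}\label{pos}
\chi_W(x)\overline{\chi_{W_0}(x)}\ \text{ is a positive integer.}
\end{equation}
By this and detection we may assume that $P$ is cyclic. Then $V$ is the cap of the tensor product of the augmentation ideals of $\cO[P/R]$, with $R$ running over some set of proper subgroups. The character of such an ideal is positive on $R$ and equal to $-1$ outside $R$. So $\chi_V$ is rational and nowhere zero, and its signs determine the set of subgroups.
\end{proof}

It follows that stability as defined in the introduction agrees with the usual notion. We call a block $B$ a \emph{twist} of a block $C$ if they are Morita equivalent by a bimodule with a self-dual endopermutation source. By Puig's theorem (see~\cite[Section 9.11]{li}), this means that their defect groups and fusion systems can be identified so that $B$ has source algebra $A^V$, where $A$ is a source algebra of $C$ and $V\in\cV(D)$ is stable under fusion. As $(A^V)^W\cong A^{VW}$, a twist of a twist is a twist.

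\begin{lemma}\label{alg}
\begin{enumerate}[(i)]
\item Algebraic modules are closed under direct sums, summands, tensor products, duals, restriction, inflation, induction and tensor induction. A module is algebraic if its restriction to a Sylow $p$-subgroup is.
\item Modules with cyclic vertices, modules whose tensor square is a $p$-permutation module, and simple modules of solvable groups are algebraic.
\item An algebraic indecomposable endopermutation $kP$-module with vertex $P$ has finite order in the Dade group.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is standard and follows from the Mackey formula. For tensor induction, note that the tensor induction of a direct sum is a sum of modules induced from subgroups, each determined by the subgroup and by a choice of one summand for each coset. The statement on solvable groups is Berger's theorem~\cite{be}. The rest follows from (i) and the definitions.
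\end{proof}

Let $S$ be a simple $kN$-module, and let a $p$-group $P$ act on $N$ and stabilise $S$. As $k^\times$ is uniquely $p$-divisible, there is exactly one action of $P$ on $S$ that extends $S$ to $N\rtimes P$. Call $S$ \emph{$\Aut$-algebraic} if this $kP$-module is algebraic for every $p$-subgroup $P\leq\Aut(N)$ stabilising $S$. Whenever $S$ extends to a group containing $N$ as a normal subgroup, the $p$-subgroups of that group act in this canonical way.

The next lemma is due to Bouc~\cite{bo}. We write $C(R)$ for the Brauer quotient.

\begin{lemma}\label{cx}
Let $C$ be a bounded complex of permutation $kP$-modules. If $C(R)$ has cohomology only in degree $0$ for every $R\leq P$, then $H^0(C)$ is a direct summand of $C^0$.
\end{lemma}

\begin{proof}
If the last nonzero term has positive degree, then the differential into it is surjective on all Brauer quotients. By induction on $|R|$ it is surjective on $R$-fixed points for all $R$, so it splits. We may therefore cancel the terms of positive degree, and dually those of negative degree.
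\end{proof}

For an irreducible character $\phi$ of a Weyl group $W$, let $a_\phi$ be Lusztig's $a$-invariant and put $\omega_\phi=\sum_t\phi(t)/\phi(1)$, the sum being over the reflections. Then $\omega_\phi=a_{\phi\otimes{\rm sgn}}-a_\phi$.

\begin{lemma}\label{weyl}
Let $W'$ be a proper parabolic subgroup of $W$, let $\phi'\in\Irr(W')$, and let $\phi$ be a constituent of $\Ind_{W'}^W\phi'$. Then $a_\phi\geq a_{\phi'}$, and if equality holds then $\omega_\phi>\omega_{\phi'}$.
\end{lemma}

\begin{proof}
We use the Kazhdan--Lusztig order on families (see~\cite{lu},~\cite{ge}). The $a$-invariant increases strictly on going down in this order, and tensoring with the sign character reverses the order. All constituents of $\Ind_{W'}^W\phi'$ lie in or below one family, whose $a$-invariant is $a_{\phi'}$. So $a_\phi\geq a_{\phi'}$, and the constituents for which equality holds have the largest value of $\omega$.

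Let $e\in\mathbb CW'$ be the central idempotent of $\phi'$, and let $\Omega$ be the sum of the reflections outside $W'$. The eigenvalues of $\Omega$ on $e\mathbb CW$ are the numbers $\omega_\phi-\omega_{\phi'}$. Its trace there is zero, since $\Omega e$ has no identity term. The group $W'$ is the stabiliser of a vector, and distinct reflections outside $W'$ send this vector to distinct vectors. They therefore lie in distinct cosets of $W'$, and so $\Omega e\neq0$. Thus the eigenvalues are not all zero, and the largest is positive.
\end{proof}

\section{Notation for groups of Lie type}\label{lie}

We use~\cite{ce},~\cite{gm} and~\cite{gls} as general references. Let $\bG$ be a simple simply connected algebraic group in characteristic $r$, with a Steinberg endomorphism $F$ such that $\hat L=\bG^F$ is quasisimple. Let $q$ be the absolute value of the eigenvalues of $F$ on the character group of an $F$-stable maximal torus.

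Call a quasisimple group \emph{special} if it is not a quotient of such an $\hat L$. A special group is a cover of an alternating group, a sporadic group or the Tits group, or is an exceptional cover of a group of Lie type. Its outer automorphism group is a $\{2,3\}$-group.

As $p\geq5$, the quotient of $\Aut(\hat L)$ by the inner-diagonal automorphisms has a cyclic normal Sylow $p$-subgroup. Its subgroup of order $n$ is generated by the restriction of a Steinberg endomorphism $F_0$ with $F_0^n=F$. Put $q_0=q^{1/n}$. Diagonal outer automorphisms of order $p$ occur only in type $A$.

Fix a regular embedding $\bG\leq\tG$ to which these endomorphisms extend, and put $\tilde L=\tG^F$. We take $\tG=GL_m$ in type $A$, and $\tG=\bG$ for $E_8$ and the Suzuki and Ree groups. In all cases we may assume that $F_0$ acts on the cocharacters of $Z(\tG)$ as $q_0$ times an automorphism of order at most $3$. Levi subgroups of $\tG$ have connected centre.

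Suppose $r\neq p$. The prime $p$ is good for $\bG$ unless $p=5$ and $\bG$ has type $E_8$. When $p$ is good for a Levi subgroup of $\bG$ or $\tG$, the centraliser in it of an abelian $p$-subgroup is again a Levi subgroup. In $E_8$, the connected centraliser of a $5$-subgroup of a torus is either a Levi subgroup or a group of type $A_4A_4$ with centre of order $5$.

We write $\cE(\tilde L,s)$ for a Lusztig series, and call it a $p'$-series if $s$ is a $p'$-element. For such $s$ we write $\cE_p(\tilde L,s)$ for the associated union of blocks and $e_s$ for its idempotent.

\section{Blocks with one simple module}\label{one}

Call a block of a quasisimple group $L$ \emph{transitive} if its simple modules are all conjugate under $\Aut(L)$. We show that these modules are $\Aut$-algebraic. The first lemma is of a familiar kind (compare~\cite[Section 2]{km13}).

\begin{lemma}\label{pair}
Suppose $r\neq p$ and let $\tilde b$ be a block of $\tilde L$. There are an $F$-stable Levi subgroup $\bM$ of $\tG$, a semisimple $p'$-element $s\in\bM^{*F}$ and $\lambda\in\cE(\bM^F,s)$ with the following properties. For a suitable parabolic subgroup, all constituents of $R_\bM^{\tG}\lambda$ lie in $\tilde b$. The Jordan correspondent $\lambda_u$ of $\lambda$ satisfies $\lambda_u(1)_p=|[\bC_0,\bC_0]^F|_p$, where $\bC_0=C_{\bM^*}(s)$.
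\end{lemma}

\begin{proof}
Suppose that $p$ is good. Take a $\tilde b$-Brauer pair $(A,b_A)$ with $A$ maximal subject to being abelian, and put $\bM=C_{\tG}(A)$. Then $b_A$ has defect group $A=Z(\bM)^F_p$. Its canonical character $\lambda$ is its only character in a $p'$-series. The Jordan degree formula gives $\lambda_u(1)_p=|\bC_0^F|_p/|A|$. This is at least $|[\bC_0,\bC_0]^F|_p$, since $Z^\circ(\bM^*)\leq Z^\circ(\bC_0)$. Unipotent characters restrict irreducibly to $[\bC_0,\bC_0]^F$, so equality holds.

We prove the claim on constituents by induction along a chain of centralisers, choosing the parabolic subgroups compatibly. We may assume $\bM\neq\tG$. Take $z\in A\setminus Z(\tG)$, put $\bH=C_{\tG}(z)$, and let $(\langle z\rangle,c)\leq(A,b_A)$. Let $\chi$ be a constituent of $R_\bM^{\tG}\lambda$, and let $\xi_c$ be the $c$-component of $\xi={}^*\!R_\bH^{\tG}\chi$. By induction $\langle{}^*\!R_\bM^\bH\xi_c,\lambda\rangle=\langle{}^*\!R_\bM^{\tG}\chi,\lambda\rangle\neq0$. So the $b_A$-component of ${}^*\!R_\bM^\bH\xi_c$ is a nonzero multiple of $\lambda$. Lusztig restriction commutes with restriction to $p$-regular elements, so $\xi_c$ does not vanish on the $p$-regular elements. For $p$-regular $y\in\bH^F$ the character formula gives $\chi(zy)=\xi(zy)=\xi(y)$. By Brauer's second main theorem $\chi$ lies in $\tilde b$.

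For $E_8$ and $p=5$, use~\cite[Theorem A(a),(c)]{km15}. It gives $(\bM,\lambda)$ with all constituents in $\tilde b$, such that $\lambda_u$ restricts to a character of central defect of $[\bC_0,\bC_0]^F$. If the centre of this group had order divisible by $p$, there would be a factor of type $SL_m^\epsilon(q')$ with $p\mid(m,q'-\epsilon)$. All unipotent characters of such a factor lie in its principal block, which has noncentral defect groups. So the restriction has defect zero.
\end{proof}

\begin{proposition}\label{defect}
Suppose $r\neq p$. Let $\tilde b\subseteq\cE_p(\tilde L,s)$ be a block covering a transitive block $b$ of $\hat L$, and put $\bC=C_{\tG^*}(s)$. Then $\tilde b$ contains some $\chi\in\cE(\tilde L,s)$ with $\chi(1)_p=|\tilde L|_p/|Z^\circ(\bC)^F|_p$.
\end{proposition}

\begin{proof}
For a class function $f$ put $\nu(f)=|\hat L|_r^{-1}\sum_uf(u)$, summing over the unipotent elements. This is the degree of the Alvis--Curtis dual of $f$. The irreducible Brauer characters of $b$ all have the same degree and the same value of $\nu$. Hence $\nu(\chi)/\chi(1)$ is constant on $\Irr(b)$, and so on $\Irr(\tilde b)$.

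Suppose that $\chi\in\cE(\tilde L,s)$ has Jordan correspondent $\psi$, lying in the family of the character $\phi$ of the Weyl group $W$ of $\bC$. The generic degree of $\psi$ is a constant multiple of $x^{a_\phi}$ times cyclotomic polynomials, and that of its dual is obtained by replacing $x^{a_\phi}$ with $x^{a_{\phi\otimes{\rm sgn}}}$ (see~\cite{lu},~\cite{gm}). Thus
\[
|\nu(\chi)|/\chi(1)=q^{\omega_\phi}.
\]
So $\omega_\phi$ takes a single value $\omega$ on $\Irr(\tilde b)\cap\cE(\tilde L,s)$.

Take $\bM$, $\lambda$ and $\bC_0$ from Lemma~\ref{pair}, replacing $s$ by a conjugate if necessary, and put $f=R_\bM^{\tG}\lambda$. Let $W'$ be the Weyl group of $\bC_0$. Let $a'$ and $\omega'$ be the invariants of the family of $\lambda_u$. On uniform functions duality commutes with Lusztig induction up to sign, so $|\nu(f)/f(1)|=q^{\omega'}$. Hence $\omega=\omega'$.

Under Jordan decomposition, the uniform projection of $f$ corresponds up to sign to the uniform projection $f'$ of $R_{\bC_0}^\bC\lambda_u$. Write $f'$ as a combination of almost characters $R_\phi$. Each $\phi$ that occurs has $\omega_\phi=\omega$, and is a constituent of $\Ind_{W'}^W\phi'$ for some $\phi'$ in the family of $\lambda_u$. The generic degree of $f'$ has valuation $a'$, while that of $R_\phi$ has valuation at least $a_\phi$. So some $\phi$ that occurs has $a_\phi\leq a'$. If $W'\neq W$, then Lemma~\ref{weyl} gives $\omega_\phi>\omega'$, a contradiction.

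Therefore $\bC=\bC_0\leq\bM^*$. Then $\chi=\pm f$ is irreducible, and $\chi(1)_p=|\tG^{*F}:\bC^F|_p\,\lambda_u(1)_p$ has the stated value.
\end{proof}

For the next lemma let $\bH$ be connected reductive in characteristic $r\neq p$, with a Steinberg endomorphism $F$. Let $\tau$ be an algebraic automorphism of $p$-power order that commutes with $F$. Let $\bK\bU$ be a Levi decomposition of a parabolic subgroup, with $\bK$ stable under $F$ and with $\bK$ and $\bU$ stable under $\tau$. Put $K=\bK^F$ and
\[
\bY=\{g\bU\in\bH/\bU : g^{-1}F(g)\in\bU F(\bU)\}.
\]
Let $s\in\bK^{*F}$ be a semisimple $p'$-element with $C_{\bH^*}(s)\leq\bK^*$, and suppose that $e=e_s\in kK$ is $\tau$-stable. By~\cite{br}, $M=H_c^{\dim\bY}(\bY,k)e$ induces a Morita equivalence between $kKe$ and $k\bH^Fe_s$. It is a module for $\Gamma=(\bH^F\times K)\rtimes\langle\tau\rangle$.

\begin{lemma}\label{geom}
The $k\Gamma$-module $M\otimes_kM$ is a $p$-permutation module. If $T$ is an algebraic module for $K\rtimes\langle\tau\rangle$, then $M\otimes_{kK}T$ is an algebraic module for $\bH^F\rtimes\langle\tau\rangle$.
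\end{lemma}

\begin{proof}
Let $C=G\Gamma_c(\bY,k)e$, where $G\Gamma_c$ is Rickard's complex~\cite{ri}. It is a bounded complex of $p$-permutation $k\Gamma$-modules, and the vertices of its terms fix points of $\bY$. In particular these vertices meet $1\times K$ trivially. For a $p$-subgroup $R\leq\Gamma$, the complex $C(R)$ computes $H_c^*(\bY^R,k)\Br_R(e)$. Let $R_2$ be the image of $R$ in $K\rtimes\langle\tau\rangle$.

We use three results, applying those of~\cite{bdr} to the disconnected group $\bH\rtimes\langle\tau\rangle$.
\begin{itemize}
\item If $\bY^R\neq\emptyset$, then $R$ is conjugate under $\bH^F\times1$ to the diagonal copy of $R_2$. The fixed variety of that copy is the Deligne--Lusztig variety of $C_\bH(R_2)$ attached to $C_\bU(R_2)$~\cite[Section 3]{bdr}.
\item $\Br_{R_2}(e)$ is a sum of idempotents of $(C_\bH^\circ(R_2),C_\bK^\circ(R_2))$-regular rational series~\cite[Proposition 4.11, Theorem 4.14]{bdr}.
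\item For a regular series, the cohomology of a Deligne--Lusztig variety is concentrated in the degree equal to its dimension~\cite[Th\'eor\`eme 11.7]{br}.
\end{itemize}
It follows that $C(R)$ has cohomology at most in degree
\[
d(R)=\dim C_\bU(R_2)-\dim C_{\bU\cap F(\bU)}(R_2).
\]

Let $\Pi$ be a Sylow $p$-subgroup of $\Gamma$. It acts on ${\rm Lie}(\bU)/{\rm Lie}(\bU\cap F(\bU))$ through $K\rtimes\langle\tau\rangle$. As $r\neq p$, this representation lifts to a complex representation $X$, and $\dim_{\mathbb C}X^R=d(R)$ for all $R\leq\Pi$. Let $\Sigma$ be the reduced chain complex of an equivariant triangulation of the one-point compactification of $X$. Then $\Sigma(R)$ has cohomology $k$, in degree $-2d(R)$.

Every Brauer quotient of $C\otimes C\otimes\Sigma$ therefore has cohomology only in degree $0$. The cohomology of this complex is $M\otimes M$. By Lemma~\ref{cx}, $M\otimes M$ is a permutation $k\Pi$-module whose point stabilisers meet $1\times K$ trivially. This proves the first claim, and shows that $M$ is algebraic.

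Now $M$ is a summand of $M\otimes M\otimes M^*$. So $M$, and hence also $M\otimes_kT$, is projective relative to the $p$-subgroups $R$ that meet $1\times K$ trivially. Thus $M\otimes_kT$ is a summand of a sum of modules $\Ind_R^\Gamma\Res_R(M\otimes_kT)$ for such $R$. Take coinvariants under $1\times K$. Each $R$ embeds in $\bH^F\rtimes\langle\tau\rangle$, and we find that $M\otimes_{kK}T$ is a summand of a sum of modules induced from the algebraic modules $\Res_R(M\otimes_kT)$.
\end{proof}

\begin{proposition}\label{qs}
Every simple module $S$ in a transitive block $b$ of a quasisimple group $L$ is $\Aut$-algebraic.
\end{proposition}

\begin{proof}
We may assume that $S$ is faithful. Let $P\leq\Aut(L)$ be a $p$-group stabilising $S$. If $L$ is special, then $b$ has cyclic defect groups, by the determination of the transitive blocks of these groups in~\cite{mns}. As $P$ consists of inner automorphisms, Lemma~\ref{alg} applies. Otherwise we inflate $S$ and assume $L=\hat L$.

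Suppose $r=p$. The blocks of positive defect correspond to the characters of $Z(L)$, and contain all simple modules except the Steinberg module~\cite{hu}. Each of these blocks therefore contains the simple modules of highest weights $\mu$ and $\mu+2\rho$, for some $\mu$ that is zero or minuscule. The first has dimension the length of the Weyl orbit of $\mu$. The second has larger dimension, because its highest weight is regular (in rank one the dimensions differ by $2$). So $S$ is the Steinberg module. After conjugation, $P$ is induced by a subgroup of $L\rtimes\langle F_0\rangle$. The extension of $S$ to this group lies in a block with cyclic defect groups, so it is algebraic.

Suppose $r\neq p$. Choose $F_0$, with $F_0^n=F$, so that $P$ is induced by a $p$-subgroup $P_1$ of $X=\tilde L\rtimes\langle F_0\rangle$ with $X=\tilde LP_1$. The simple $k\tilde L$-modules lying over $S$ form one orbit under the $p'$-group ${\rm Hom}(\tilde L/L,k^\times)$. So $P_1$ stabilises one of them, say $\tilde S$, and $\tilde S$ extends to $X$.

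The $S$-isotypic component of $\tilde S$ is a $kP_1$-summand of the form $S\otimes U$. Here $U$ is an irreducible projective representation of the stabiliser of $S$ in the solvable group $X/L$, and it remains irreducible on the stabiliser in the abelian group $\tilde L/L$. So $U$ is algebraic and has dimension prime to $p$. Then $S$ is a summand of $S\otimes U\otimes U^*$. It therefore suffices to show that the extension of $\tilde S$ to $X$ is algebraic.

Let $\tilde b\subseteq\cE_p(\tilde L,s)$ be the block of $\tilde S$. The class of $s$ is $F_0^*$-stable and $\bC=C_{\tG^*}(s)$ is connected, so by Lang's theorem we may assume $F_0^*(s)=s$. Let $\bK$ be an $F_0$-stable Levi subgroup dual to $\bK^*=C_{\tG^*}(Z^\circ(\bC))$, and put $K=\bK^F$. Then $\bC\leq\bK^*$ and $Z^\circ(\bK^*)=Z^\circ(\bC)$. The character $\chi$ of Proposition~\ref{defect} equals $\pm R_\bK^{\tG}\kappa$ for some $\kappa\in\cE(K,s)$, and $\kappa(1)_p=|K:Z(\bK)^F|_p$. So $\kappa$ is a character of defect zero of $K/Z(\bK)^F_p$.

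Following~\cite{ru}, put $\bH=\tG^n$, let $\tau$ be the cyclic shift of the factors, and give $\bH$ the Steinberg endomorphism $F'=F_0\tau$. The first projection identifies $\bH^{F'}$ with $\tilde L$, and $\tau$ acts on this group as $F_0^{-1}$. Let $\bK\bU$ be any parabolic subgroup of $\tG$ with Levi complement $\bK$. Then $\bK^n$, $\bU^n$ and $(s,\ldots,s)$ satisfy the hypotheses of Lemma~\ref{geom}.

The resulting Morita equivalence is $\tau$-equivariant. It takes $\tilde S$ to a $\tau$-stable simple module in the block of $\kappa$. The extension $T$ of this module to $(K/Z(\bK)^F_p)\rtimes\langle\tau\rangle$ lies in a block with cyclic defect groups, so it is algebraic. By Lemma~\ref{geom}, so is $M\otimes_{kK}T$, which is the extension of $\tilde S$ to $X$.
\end{proof}

\begin{proposition}\label{onesimple}
If $S$ is the only simple module in its block of $kG$, then $S$ is algebraic. A nilpotent block with defect group $D$ has source algebra $\End_\cO(V)\otimes_\cO\cO D$ for some $V\in\cV(D)$.
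\end{proposition}

\begin{proof}
We use induction on $|G:Z(G)|$, the abelian case being clear. Let $N/Z(G)$ be a minimal normal subgroup of $G/Z(G)$. Let $S_1$ be a simple submodule of $\Res_NS$ and let $I$ be its stabiliser. By Clifford theory there is a central $p'$-extension $\hat I$ of $I$, containing $N$ as a normal subgroup, such that
\[
S\cong\Ind_I^G(\hat S_1\otimes S_2).
\]
Here $\hat S_1$ extends $S_1$ to $\hat I$, and $S_2$ is a simple $k[\hat I/N]$-module.

On the block of $S_2$, the functor $\Ind_I^G(\hat S_1\otimes-)$ is exact and fully faithful, and preserves simplicity. So $S_2$ has no nonsplit extension with a different simple module, in either order. It is thus alone in its block, and it is algebraic by induction. It remains to treat $\hat S_1$. Let $P$ be a Sylow $p$-subgroup of $\hat I$.

If $N$ is solvable, then $\hat S_1$ is simple for the solvable group $NP$, so it is algebraic. Otherwise $N=Z(G)L_1\cdots L_t$ with the $L_i$ quasisimple, and $S_1=T_1\otimes\cdots\otimes T_t$. Let $T_1'$ be a simple module in the block of $T_1$. Then $T_1'\otimes T_2\otimes\cdots\otimes T_t$ lies in the block of $S_1$. So it is a constituent of $\Res_NS$, and is $G$-conjugate to $S_1$. Comparing the isomorphism types of the pairs $(L_i,T_i)$, with multiplicities, gives $(L_1,T_1')\cong(L_1,T_1)$. Hence the block of $T_1$ is transitive, and the same holds for each $T_i$.

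By Proposition~\ref{qs} each $T_i$ is an algebraic $kN_P(L_i)$-module. By uniqueness of the action of $P$, the $kP$-module $\hat S_1$ is the tensor product, over the $P$-orbits on the $L_i$, of the modules tensor induced from these. So it is algebraic.

Finally, a nilpotent block has source algebra $\End_\cO(V)\otimes_\cO\cO D$, where $V$ is an indecomposable endopermutation lattice of determinant one and $k\otimes V$ is a source of the simple module~\cite{pu88}. By Lemma~\ref{alg}, $V\in\cV(D)$.
\end{proof}

\section{Defect groups of small class}\label{small}

In this section $L$ is a quasisimple normal subgroup of $LD$, where $D$ is a $p$-group of class at most $p-3$. We are given a $D$-stable block $b$ of $L$ with $\Br_D(b)\neq0$ and with defect group $Q=D\cap L$. We assume that $L/Z(L)$ is neither sporadic nor of Lie type in characteristic $p$.

\begin{proposition}\label{power}
The group $Q$ is abelian, and every subgroup of $Q$ is normal in $D$.
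\end{proposition}

\begin{proof}
Suppose that $x\in D$ acts on $L$ as conjugation by a $p$-element $g\in L$. Then $Q\langle g\rangle$ is a $p$-group centralised by $C_L(D)$. So $\Br_{Q\langle g\rangle}(b)\neq0$, and $g\in Q$.

If $L$ is special, it is therefore enough to show that $Q$ is abelian. For covers of alternating groups, $Q$ is isomorphic to a Sylow $p$-subgroup of a symmetric group~\cite{ca}, so it is abelian or contains $C_p\wr C_p$. The latter has class $p$. In the other cases $|L|_p\leq p^2$.

Now let $L$ be a quotient of $\hat L$, with $r\neq p$. The group $D$ acts on $\hat L$ and stabilises the block $\hat b$ dominating $b$, and $\Br_D(\hat b)\neq0$. The Sylow $p$-subgroup $\hat Q$ of the preimage of $Q$ is a $D$-stable defect group of $\hat b$.

\medskip
{\it Step 1: $\hat Q$ lies in a torus of $\bG$.} For Suzuki and Ree groups $p$ does not divide the order of the Weyl group, and this is clear. For the other groups we first find a connected reductive $F$-stable subgroup $\bH$, with all components of type $A$, such that $\hat Q$ is a defect group of a block of $\bH^F$.

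If $p=5$ and some $z\in Z(\hat Q)$ has centraliser of type $A_4A_4$ in $E_8$, take $\bH=C_\bG(z)$. Otherwise $\bM=C_\bG(Z(\hat Q))$ is a Levi subgroup, and $\hat Q$ is a defect group of a block of $\bM^F$. Write $\bM=\bH\bM_1$, where $\bM_1$ is the product of the components not of type $A$, and $\bH$ is the product of the others with $Z^\circ(\bM)$. As $Z(\bM_1)$ is a $\{2,3\}$-group, the central product $\bH^F\bM_1^F$ has $p'$-index in $\bM^F$. The normal subgroup $\hat Q\cap\bM_1$ of $\hat Q$ meets $Z(\hat Q)\leq Z(\bM)$ trivially, so it is trivial. Hence $\bH$ is as required.

Let $\bH_1$ be the fibre product, over $\bH_{\rm ad}$, of $\bH$ and the corresponding product of general linear groups. Then $\bH_1$ maps onto $\bH$ with kernel a central torus. It also embeds, with the same derived subgroup, in a product $\bH_2$ of general linear groups and a torus. So $\hat Q$ is the image of $Q_2\cap\bH_1^F$ for a defect group $Q_2$ of a block of $\bH_2^F$.

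By~\cite{fs}, $Q_2$ is a direct product of groups $C_{p^c}\wr C_p\wr\cdots\wr C_p$, in their standard embeddings. If it is not abelian, then it contains a subgroup $C_p^{p-1}\rtimes C_p$ of class $p-1$ consisting of matrices of determinant one. This subgroup maps to $Q$ with central kernel, so $Q$ has class at least $p-2$, a contradiction. Hence $Q_2$ is abelian and lies in a torus, and so does $\hat Q$. In type $A$ the same argument shows that the blocks of $\tilde L$ covering $\hat b$ have abelian defect groups.

\medskip
{\it Step 2: if $x\in D$ acts as an inner-diagonal automorphism, then it is induced by an element of $\tilde{\bM}=C^\circ_{\tG}(\hat Q)$.} Outside type $A$ the automorphism is inner, so it is induced by an element of $\hat Q$, and $\hat Q\leq\tilde{\bM}$ by Step 1. In type $A$ let a $p$-element $g\in\tilde L$ induce it. Then $\Br_{\hat Q\langle g\rangle}(\hat b)\neq0$, so $\hat Q\langle g\rangle$ lies in a defect group of a block covering $\hat b$. Thus $g$ centralises $\hat Q$, and centralisers in $GL_m$ are connected.

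\medskip
{\it Step 3: each $x\in D$ acts on $\hat Q$ as a power map.} By Step 2 we may assume that $x$ has order $n>1$ modulo inner-diagonal automorphisms. We may also assume that $\tilde{\bM}$ is a Levi subgroup, since otherwise $|\hat Q|=5$. Then $\bS=Z(\tilde{\bM})$ is a torus containing $\hat Q$. Put $\bS_0=(\bS\cap\bG)^\circ$. As $\hat Q=O_p(N_{\hat L}(\hat Q))$, we have $(\bS_0^F)_p\leq\hat Q$.

After changing the generator of $\langle x\rangle$, we may assume that $x$ is induced by $\sigma={\rm ad}(g)\circ F_0$, where $g\in\tilde L$ and $F_0^n=F$. Then $\sigma$ stabilises $\bS$. By Step 2 applied to $x^n$, we have $\sigma^n=F$ on $\bS$.

Let $Y$ be the summand of $Y(\bS)\otimes\ZZ_p$ on which $\sigma-1$ is topologically nilpotent, and define $Y_0$ in the same way for $\bS_0$. Since $n$ is a power of $p$,
\[
\bS^F_p\cong Y/(\sigma^n-1)Y,\qquad(\bS_0^F)_p\cong Y_0/(\sigma^n-1)Y_0.
\]
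Choose $u\in1+p\ZZ_p$ such that $u^2/q_0^2$ is a root of unity. Then $\gamma=u^{-1}\sigma$ has finite order on $Y$ and is unipotent modulo $p$, so its order is a power of $p$. It is trivial on the part of $Y$ coming from $Z(\tG)$, by the choice of $\tG$. Hence $x$ acts on $Z(\tG)^F_p$ as the $u$-th power map. If $\gamma=1$ on $Y$, the same is true on $\hat Q$ and we are done.

Otherwise $\gamma$ is nontrivial on $Y_0$. Then $(\bS_0^F)_p$ has a quotient
\[
R=\ZZ_p[\zeta]/((u\zeta)^n-1),
\]
on which $x$ acts as $u\zeta$, for some root of unity $\zeta\neq1$ of $p$-power order. Normalise the valuation by $v(\zeta-1)=1$. Then $v(p)\geq p-1$ and $v(u\zeta-1)=1$, so $v((u\zeta)^n-1)\geq p$. On the other hand, the bound on the class of $D$ shows that $(x-1)^{p-3}$ maps $\hat Q$ into $Z(\bG)^F_p$. So $(x-u)(x-1)^{p-3}$ annihilates $R$. But it acts as an element of valuation $p-2$, a contradiction.
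\end{proof}

\begin{corollary}\label{split}
If $b$ is not nilpotent, then $Q$ contains a nontrivial cyclic subgroup that is normal in $D$ and has a complement in $D$.
\end{corollary}

\begin{proof}
Regard $b$ as a block of $LD$, with defect group $D$ and fusion system $\mathcal F$. As $Q$ is abelian and $b$ is not nilpotent, $\Aut_{\mathcal F}(Q)$ contains a nontrivial $p'$-automorphism. This commutes with the power maps induced by $D$, so it extends to $D$ by the extension axiom. Taking a $p'$-part, we obtain a nontrivial $p'$-automorphism $\alpha$ of $D$ induced by an element of $L$. Then $A=[D,\alpha]$ is a nontrivial subgroup of the abelian group $Q$, and $D=A\rtimes C_D(\alpha)$ by coprime action. Write $A=A_1\times A_2$ with $A_1$ cyclic and nontrivial. Both factors are normal in $D$, and $A_2C_D(\alpha)$ is a complement to $A_1$.
\end{proof}

\section{Reductions}\label{red}

As in~\cite{ae}, a pair $(G,B)$ is \emph{reduced} if the following hold. Every block of a normal subgroup covered by $B$ is $G$-stable. If $B$ covers a nilpotent block of $N\lhd G$, then $N\leq Z(G)O_p(G)$ and $O_{p'}(N)\leq Z(G)\cap G'$.

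\begin{proposition}\label{twist}
Every block is a twist of a reduced block with the same defect group, fusion system and K\"ulshammer--Puig class.
\end{proposition}

\begin{proof}
By~\cite[Proposition 6.1]{ae}, a reduced block with these invariants is reached by finitely many Fong--Reynolds and K\"ulshammer--Puig equivalences. The former preserve the source algebra.

For the latter, let $c$ be a $G$-stable nilpotent block of $N\lhd G$, and let $P$ be a maximal $p$-subgroup of $G$ with $\Br_P(c)\neq0$. Then $c$ is a nilpotent block of $NP$, with source algebra $\End_\cO(W)\otimes_\cO\cO P$, say. The equivalence is induced by a summand of a module induced from $W$ on a diagonal copy of $P$ (\cite{kp},~\cite[Section 8.12]{li}). So its source is the cap of a restriction of $W$. By Proposition~\ref{onesimple} we may take $W\in\cV(P)$, and then this source is self-dual.
\end{proof}

\begin{lemma}\label{comp}
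Let $(G,B)$ be reduced, with defect group $D$ of class at most $p-3$, and let $L$ be a component of $G$. Then $D$ normalises $L$. The block $b$ of $L$ covered by $B$ is not nilpotent, has defect group $D\cap L$, and satisfies $\Br_D(b)\neq0$.
\end{lemma}

\begin{proof}
The block of the layer $E(G)$ covered by $B$ is $G$-stable, so $b$ is unique and has defect group $Q=D\cap L$. If $b$ were nilpotent, then $B$ would cover a nilpotent block of the product of the conjugates of $L$, which is impossible. So there is $y\in Q\setminus Z(L)$. If $x\in D$ does not normalise $L$, then the commutator $[y,x,\ldots,x]$ with $p-1$ entries $x$ has a noncentral factor in $L^{x^{p-1}}$. This contradicts the bound on the class. Finally $Bb=B$ as idempotents if $L\lhd G$, and in general $b$ is a factor of the block idempotent of $E(G)$, so $\Br_D(b)\neq0$.
\end{proof}

\noindent{\sc Proof of Theorem}~\ref{puig}.
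As $\cV(D)$ is finite, by Proposition~\ref{twist} it suffices to bound $|G|$ for reduced pairs $(G,B)$ with defect group $D$. By Lemma~\ref{comp} and Corollary~\ref{split}, each component $L$ is sporadic or of Lie type in characteristic $p$ modulo its centre. In the second case $D\cap L$ is a Sylow $p$-subgroup of $L$ by~\cite{hu}, so $|L|$ is bounded in terms of $|D|$. There are at most $\log_p|D|$ components, and $O_p(G)\leq D$. As $F^*(G)=Z(G)O_p(G)E(G)$ contains its centraliser, $|G:Z(G)|$ is bounded. Finally $O_{p'}(G)\leq Z(G)\cap G'$ is bounded by the order of the Schur multiplier of $G/Z(G)$.
\hfill$\Box$

\begin{proposition}\label{class}
Let $(G,B)$ be reduced with extraspecial defect group $D$. Then one of the following holds.
\begin{enumerate}[(i)]
\item $B$ has maximal defect and $G$ is as in Theorem~\ref{main}(a)--(d), with $D\cong p_+^{1+2}$ in cases (b)--(d).
\item $D\cong p_-^{1+2}$, the group $G/Z(G)$ is almost simple of Lie type in characteristic different from $p$, and $D\cap E(G)$ is cyclic of order $p^2$.
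\end{enumerate}
\end{proposition}

\begin{proof}
Write $|D|=p^{1+2n}$ and $Z=Z(D)$. Suppose first that $E(G)=1$, and put $R=O_p(G)$. Then $C_G(R)=Z(R)\times O_{p'}(G)$, so $D$ is a Sylow $p$-subgroup and $C_D(R)\leq R$. If $R=D$ we have case (a), so assume $R<D$. The next step is a group-theoretic form of a result of Stancu~\cite{st}.

If $\Phi(R)\neq1$, then $\Phi(R)=Z$ and $D$ centralises $R/\Phi(R)$. The centraliser of $R/\Phi(R)$ in $G$ is $R\times O_{p'}(G)$, so this is impossible. Thus $R$ is elementary abelian of order $p^{n+1}$. The image $\bar D$ of $D$ in $GL(R)$ is the group of all transvections with centre $Z$. It is a Sylow $p$-subgroup of $G/C_G(R)$ and is not normal, so it has a conjugate with a different centre. If $n\geq2$, that conjugate contains a nontrivial transvection fixing $Z$. This element normalises $\bar D$ without lying in it, a contradiction.

So $n=1$ and $SL_2(p)\leq G/C_G(R)\leq GL_2(p)$. As in~\cite[Proposition 6.2]{ae}, the Schur multiplier of $G/O_{p'}(G)$ is a $p$-group, so $O_{p'}(G)=1$. The extension splits because $-1$ acts on $R$ without nonzero fixed points. This is case (b).

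Now let $L$ be a component and put $Q=D\cap L$. By Lemma~\ref{comp}, $Q$ is a nontrivial normal subgroup of $D$, so $Z\leq Q$. Thus if $p\nmid|Z(L)|$, then $L$ is the only component, $O_p(G)=1$, and $G/Z(G)$ is almost simple.

If $L/Z(L)$ is sporadic, then $p\nmid|Z(L)|$ and $D\leq L$. By~\cite{ae11}, $D\cong p_+^{1+2}$ is a Sylow $p$-subgroup and we have case (d).

Suppose that $L/Z(L)$ is of Lie type in characteristic $p$. Again $p\nmid|Z(L)|$. Now $Q$ is a Sylow $p$-subgroup of $L$ with $|Q'|\leq p$, so $L/Z(L)$ is $PSL_2(p^f)$, $PSL_3(p)$ or $PSU_3(p)$. In the first case $Q$ is abelian, so some element of $D$ acts on $Q\cong\mathbb F_{p^f}$ as a Galois automorphism of order $p$. Then $D$ has class at least $p$, a contradiction. The other two groups give case (c).

For any other $L$, Proposition~\ref{power} gives $\Omega_1(Q)\leq Z$, so $Q$ is cyclic. As the block of $L$ is not nilpotent, $p\nmid|Z(L)|$. By Corollary~\ref{split}, a subgroup of $Q$ containing $Z$ has a complement in $D$. This complement is abelian and meets $Z$ trivially, so it has order at most $p^n$. As $|Q|\leq p^2$, we get $n=1$ and $|Q|=p^2$. Then $p$ divides $|\Out(L)|$, so $L$ is of Lie type and (ii) holds.
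\end{proof}

Case (ii) does occur, for example for $p=5$ and the principal block of $\Aut(Sz(32))$.

\medskip
\noindent{\sc Proof of Corollary}~\ref{inertial}.
Let $D$ be a defect group of $B$. Let $E$ be the inertial quotient and $\alpha$ the K\"ulshammer--Puig class. By Propositions~\ref{twist} and~\ref{class}, $B$ is a twist of a block with normal defect group $D$ and the same $E$ and $\alpha$. By~\cite[Theorem 6.14.1]{li}, this block and the Brauer correspondent of $B$ both have source algebra $\cO_\alpha(D\rtimes E)$. Morita equivalences over $\cO$ preserve heights.
\hfill$\Box$

\section{Realising the twists}\label{real}

The construction below adapts that of Mazza~\cite{ma} so as to respect fusion.

\begin{proposition}\label{exist}
Let $H$ be a finite group with Sylow $p$-subgroup $D$, and let $A$ be a source algebra of a block $C$ of $H$ of maximal defect. There are $2^{c(H)}$ elements $V\in\cV(D)$ that are $H$-stable. For each of them, $A^V$ is a source algebra of a block with defect group $D$.
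\end{proposition}

\begin{proof}
Consider the functions $\epsilon$ from the conjugacy classes of nontrivial cyclic $p$-subgroups of $H$ to $\{\pm1\}$. Say that $\epsilon$ is \emph{realised} if there are a group $\tilde H$ with a normal $p'$-subgroup $N$ such that $\tilde H/N=H$, and an $\cO\tilde H$-lattice $\Theta$, with these properties: $\Theta$ is absolutely irreducible on $N$, and its character takes nonzero rational values on $p$-elements, with signs given by $\epsilon$.

Suppose that this holds, and identify $D$ with a Sylow $p$-subgroup of $\tilde H$. Then $\End_\cO(\Theta)$ is a block of $\cO N$, so $\Res_D\Theta$ is an endopermutation lattice of rank prime to $p$. By Proposition~\ref{onesimple} applied to $ND$, its cap is the tensor product of some $V\in\cV(D)$ with a linear character. By (\ref{pos}) this character is real, hence trivial, and $\epsilon_V=\epsilon$. Now $\End_\cO(\Theta)\otimes_\cO C$ is a block of $\cO\tilde H$, with defect group $D$ and source algebra $A^V$. By Lemma~\ref{sign} it therefore suffices to realise every $\epsilon$. The realised functions form a group, as one sees from fibre products over $H$.

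Choose an odd prime $\ell$ that is a primitive root modulo $p^2$. Let $J_0$ be the normaliser in $Sp_{p-1}(\ell)$ of a subgroup of order $p$, and put $J=\ell_+^{1+(p-1)}\rtimes J_0$. Then $J/O_{p'}(J)\cong C_p\rtimes C_{p-1}$. The Weil character $\theta$ of $J$ is irreducible on $O_{p'}(J)$ and is realisable over $\cO$. On an element of order $p$ its value is rational of absolute value $1$, since the element has no nonzero fixed vector. As $\theta(1)=\ell^{(p-1)/2}\equiv-1\pmod p$, that value is $-1$.

Let $U\leq H$ be a nontrivial cyclic $p$-subgroup. Let $X$ be the product of $U$ with a Sylow $2$-subgroup of $N_H(U)$, and put $m=|H:X|$. There is a homomorphism $X\to C_p\rtimes C_{p-1}$ that maps $U$ onto $C_p$. It gives a homomorphism
\[
H\to X\wr S_m\to(C_p\rtimes C_{p-1})\wr S_m.
\]
Let $\tilde H$ be the pullback of $J\wr S_m$ along this map, and let $\Theta$ afford the $m$-th tensor power of $\theta$.

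The value of $\Theta$ on a $p$-element lifting $y\in H$ is a product over the cycles of $y$ on $H/X$. A cycle of length $j$ through $gX$ contributes $-1$ if $g^{-1}y^jg$ generates $U$, and $\theta(1)$ otherwise. So the value is positive if $|y|\leq|U|$ and $\langle y\rangle$ is not conjugate to $U$. If $\langle y\rangle=U$, the value is negative, because $|N_H(U):X|$ is odd. As $U$ varies these sign functions form a unitriangular system, so they generate all the functions $\epsilon$.
\end{proof}

\noindent{\sc Proof of Theorem}~\ref{nilp}.
Combine Proposition~\ref{onesimple} with Proposition~\ref{exist} for $H=D$. The algebras obtained are pairwise non-isomorphic as interior $D$-algebras, because $k\otimes V$ is the restriction to $D$ of the simple module.
\hfill$\Box$

\medskip
\noindent{\sc Proof of Theorem}~\ref{main}.
By Proposition~\ref{exist}, all the listed algebras occur. Conversely, by Propositions~\ref{twist} and~\ref{class}, a block with defect group $D$ has source algebra $A^V$, where $A$ is a source algebra of a block $C$ of maximal defect of a listed group $H$, and $V\in\cV(D)$ is stable under the fusion system $\mathcal F$ of $C$. It remains to see that $\mathcal F$ is the fusion system of $H$.

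In each case $O_{p'}(H)$ is central, $N_H(Z(D))=N_H(D)$, and $C_H(D)=Z(D)\times O_{p'}(H)$. This is clear in (a) and (b), follows from the structure of the Borel subgroups in (c), and can be read from~\cite{atlas} in (d). Let $R\leq D$ with $C_D(R)\leq R$. Then $C_H(R)$ normalises $D$, and its $p'$-elements centralise $D$ by Thompson's lemma. So $C_H(R)=Z(R)\times O_{p'}(H)$. This group has just one block over the character of $O_{p'}(H)$ determined by $C$, and so $\Aut_{\mathcal F}(R)=\Aut_H(R)$. Alperin's fusion theorem completes the proof.
\hfill$\Box$

\end{document}
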